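\documentclass[a4paper]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\LL{\mathbb{L}}
\def\ii{{\mathrm i}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}
\def\cR{\mathcal{R}}
\def\cU{\mathcal{U}}
\numberwithin{equation}{section}

\begin{document}

\title{Algebraic domains and the Pompeiu problem}
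\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Pompeiu--Schiffer conjecture for algebraic domains in every dimension: a bounded Lipschitz domain whose boundary is homeomorphic to a sphere and lies in an algebraic hypersurface has the Pompeiu property unless it is a ball. We first show, by passing to the Borel plane, that the vanishing of a Fourier transform on one sphere produces a linear relation on all concentric spheres. We then use the formal solutions at the irregular singularity to confine this relation to a block of rank two. Next, we extract from the block a radial factor, which forces the domain to be a tube around a closed submanifold. The argument applies to every solution of the Helmholtz equation with rational Cauchy data, so it also proves Berenstein's conjecture for the same domains.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

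A bounded domain $\Omega\subset\R^n$ has the Pompeiu property if zero is the only continuous function whose integral vanishes over every congruent copy of $\Omega$. The problem of describing these domains was raised by D.~Pompeiu in~\cite{Pom29}. Balls do not have the property. By~\cite{BST73}, it fails exactly when the Fourier transform of the characteristic function $\chi_\Omega$ vanishes on a complex sphere $\xi\cdot\xi=\lambda_0\neq0$. For a Lipschitz domain with connected boundary this leads to a solution of
\begin{equation}\label{eq:schiffer}
\Delta u=\lambda_0u \ \text{ in }\Omega,\qquad u=1,\quad \partial_\nu u=0\ \text{ on }\partial\Omega .
\end{equation}
The Pompeiu conjecture~\cite{Wil76}, known in the form~\eqref{eq:schiffer} as Schiffer's conjecture~\cite[Problem 80]{Yau82}, states that $\Omega$ is then a ball if its boundary is homeomorphic to a sphere. The same statement for the data $u=0$, $\partial_\nu u=1$ is Berenstein's conjecture~\cite{Ber80}.

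Williams~\cite{Wil81} proved that~\eqref{eq:schiffer} forces the boundary to be real-analytic. Berenstein~\cite{Ber80} and Berenstein and Yang~\cite{BY87} showed that $\Omega$ is a ball if~\eqref{eq:schiffer} is solvable for infinitely many $\lambda_0$. For a single $\lambda_0$ analyticity appears not to suffice, since planar counterexamples have recently been announced~\cite{CD26,CS26}. We have not examined these constructions and make no use of them.

Much of the work on a single $\lambda_0$ concerns domains bounded by algebraic hypersurfaces. Ellipses were treated in~\cite{BST73}. The results closest to ours are those of Garofalo and Segala~\cite{GS94} and of Ebenfelt~\cite{Ebe93,Ebe94}. They use steepest descent and the singularities of the Schwarz function to handle large classes of planar domains, including the conformal images of a disc under rational maps. For $n\geq3$ the results on algebraic domains known to us concern particular families, such as ellipsoids~\cite{Joh94} and solid tori~\cite{BK97}. A related rigidity question, Arnold's problem on algebraically integrable bodies~\cite{ABKVY22}, was recently solved for smooth convex bodies in~\cite{Sha26}.

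In this paper we settle the algebraic case in all dimensions. We prove that \emph{a bounded Lipschitz domain in $\R^n$, $n\geq2$, whose boundary is homeomorphic to a sphere and is contained in the zero set of a nonzero polynomial, has the Pompeiu property unless it is a ball} (Theorem~\ref{thm:pompeiu}). No assumption is made on convexity, on the degree, or on the complex singularities of the boundary. The same rigidity holds for all Cauchy data that are rational in the point and the unit normal, in particular for Berenstein's problem (Theorem~\ref{thm:main}). For $n\leq3$ it is enough that the boundary be connected. For $n\geq4$ and connected boundaries of other topological types, we show that any exception is a tube of constant radius around a closed submanifold, but we do not exclude all such tubes.

Our view of the Fourier transform is suggested by the work of Carlet and Hern\'andez Iglesias~\cite{CH22} on the Dubrovin equation of the 2D Toda Frobenius manifold. They consider integrals $\oint e^{\zeta W}dz/z$ with $W$ in a pencil of two superpotentials. These integral solutions have trivial monodromy and do not reveal the structure of the equation. The structure is found from their formal expansions at $\zeta=\infty$, whose exponents are a Legendre transform, and from the Borel transforms of those expansions. At a special point the equation breaks into Bessel blocks of rank two, indexed by antipodal pairs of critical points. The Fourier transform of a planar domain is an integral of the same kind, with the two coordinates as superpotentials, and the special point corresponds to a conic. In the opposite direction, we show that a sphere of zeros forces antipodal pairs and a block of rank two.

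First, we place the Fourier transform in a differential system whose Borel transform has regular singularities. This allows us to deform a relation that holds on one sphere to all concentric spheres. We then apply the stationary phase method, in the spirit of~\cite{Ber80,BY87}, to pair the critical points of the height functions. The formal solution at one critical point is unique, and this reduces the relation to one with two terms. Finally, we use that relation to write a distribution on the boundary as a convolution with a radial distribution, and read off the shape of the domain from the supports.

\subsection*{Organization of the paper}

In Section~\ref{sec:layers} we introduce layers on the boundary and their transforms. In Section~\ref{sec:borel} we deform the relation. In Section~\ref{sec:antipodal} we construct the antipodal involution, and in Section~\ref{sec:formal} the block of rank two. In Section~\ref{sec:radial} we find the radial factor, and in Section~\ref{sec:rigidity} we deduce the main theorems. A support lemma is proved in Appendix~\ref{sec:support}.

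\section{Layers on an algebraic hypersurface}\label{sec:layers}

In this section, we fix the setting and collect the elementary facts used later.

\subsection{The domain}

Let $n\geq2$. By an \emph{algebraic domain} we mean a bounded domain $\Omega\subset\R^n$ whose boundary $M$ is a connected real-analytic hypersurface contained in the zero set of a nonzero polynomial. We denote by $\nu$ the outer unit normal and by $d\sigma$ the area measure. The principal curvatures are the eigenvalues of $d\nu$.

The ring $C^\omega(M)$ of complex-valued analytic functions has no zero divisors. The polynomials vanishing on $M$ therefore form a prime ideal, generated by an irreducible real polynomial $f$. On $M$ we have $\nabla f=\gamma\nu$ with $0\neq\gamma\in C^\omega(M)$. Inside the fraction field of $C^\omega(M)$, let $\C(M)$ be the field generated by the coordinates $x_i$, and let $\C(M,\nu)$ be the field generated by the $x_i$ and the $\nu_i$. Then $\C(M,\nu)=\C(M)(\gamma)$ and $\gamma^2\in\C(M)$.

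\subsection{Layers}

For a compactly supported distribution $\mu$ and $\xi\in\C^n$ we put
\[
\hat\mu(\xi)=\langle\mu,e^{\xi\cdot x}\rangle,\qquad \lambda=\xi\cdot\xi .
\]
The operators $x_j$, $\partial_j$, $\Delta$ become $\partial_{\xi_j}$, $-\xi_j$, $\lambda$. We also write $\xi=\zeta\omega$ with $\omega$ in the complex sphere $S=\{\omega\cdot\omega=1\}$, so that $\lambda=\zeta^2$.

A \emph{layer} is a distribution of the form
\[
\langle\mu,v\rangle=\sum_{j=0}^m\int_M g_j(x)\,\partial_t^j v(x+t\nu(x))\big|_{t=0}\,d\sigma,\qquad g_j\in C^\omega(M).
\]
The $g_j$ are unique. If $g_m\neq0$, we call $m$ the \emph{order} and $g_m$ the \emph{leading coefficient}. A nonzero layer has support equal to $M$.

In the coordinates $(x,t)$ one sees that layers are stable under differentiation and under multiplication by polynomials. For a layer of order $m$ we have $f^m\mu=m!\,\gamma^mg_m\,d\sigma$. The Laplacian raises the order by two and preserves the leading coefficient. Hence, if $\cC$ denotes the space of layers of order at most one,
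\begin{equation}\label{eq:free}
\{\text{layers}\}=\C[\Delta]\otimes_\C\cC .
\end{equation}

\subsection{Rational Cauchy data}

A \emph{solution with rational Cauchy data} is a nonzero $u\in C^1(\overline\Omega)$ such that
\[
\Delta u=\lambda_0u\ \text{ in }\Omega,\qquad \lambda_0\in\C^*,\qquad u|_M,\ \partial_\nu u\in C^\omega(M)\cap\C(M,\nu).
\]
Until the end of Section~\ref{sec:radial} we fix an algebraic domain, such a solution, and a square root $\zeta_0$ of $\lambda_0$.

Let $\cM$ be the module of layers generated over the Weyl algebra $\C[x]\langle\partial\rangle$ by the measures $\partial_\nu u\,d\sigma$ and $u\nu_j\,d\sigma$. By Green's formula
\begin{equation}\label{eq:mu0}
\mu_0:=(\Delta-\lambda_0)(u\chi_\Omega)=-\partial_\nu u\,d\sigma-\sum_j\partial_j(u\nu_j\,d\sigma)\in\cM .
\end{equation}
In particular $\hat\mu_0$ vanishes on the sphere $\lambda=\lambda_0$. We denote by $\cE$ the $\C(\xi)$-span of the functions $\hat\mu$, $\mu\in\cM$. It is stable under differentiation.

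\subsection{Critical points}\label{sec:critical}

Choose a small connected open subset $U$ of the real unit sphere such that $\pm U$ consists of regular values of $\nu$. For $\omega\in U$ the function $\omega\cdot x$ has finitely many critical points $p_j(\omega)$ on $M$. They are non-degenerate and analytic in $\omega$, and each $p_j(U)$ is open in $M$. We write
\[
\nu(p_j)=\epsilon_j\omega,\qquad \epsilon_j=\pm1,\qquad h_j(\omega)=\omega\cdot p_j(\omega).
\]
Both signs occur, at the maximum and at the minimum. The critical values $h_j$ are the branches of the Legendre transform of $M$: the extension of $h_j$ that is homogeneous of degree one has gradient $p_j$. Shrinking $U$, we assume that each difference $h_j-h_l$ is either constant or free of critical points.

Let $\mu$ be a layer of order $m$ with leading coefficient $g$. The stationary phase formula~\cite[\S7.7]{Hor83} gives, after shrinking $U$ again,
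\begin{equation}\label{eq:sp}
\hat\mu(\zeta\omega)=\zeta^{m-\frac{n-1}2}\Big(\sum_j\epsilon_j^m\,g(p_j)A_j\,e^{\zeta h_j}+O(|\zeta|^{-1})\Big),
\end{equation}
uniformly in $\omega\in U$, as $\Im\zeta\to+\infty$ with $\Re\zeta$ bounded. The functions $A_j(\omega)$ are analytic and independent of $\mu$, and $A_j^2$ is a nonzero constant multiple of $1/\det d\nu(p_j)$.

\section{Integral solutions and the Borel plane}\label{sec:borel}

In this section, we show that the vanishing of $\hat\mu_0$ on one sphere extends to a relation on the neighbouring spheres.

\subsection{Modules of Laplace type}

All $D$-modules are algebraic, and regularity includes regularity at infinity. Regular holonomic modules are stable under subquotients, and regular holonomic complexes are stable under direct images, inverse images and tensor products~\cite[Chapter 6]{HTT08}.

Let $B$ be a smooth irreducible affine variety and let $\cR$ be a regular holonomic module on $B\times\C_t$. We set $\zeta=-\partial_t$ and $\partial_\zeta=t$, so that $t$ is the coordinate on the Borel plane. Then $\cH=\C[\zeta^{\pm1}]\otimes_{\C[\zeta]}\cR$ is a $D$-module on $B\times\C^*_\zeta$. We say that such modules are \emph{of Laplace type over $B$}. We denote by $H^i(\cH)$ the cohomology of the de Rham complex of $\cH$ along $B$, which starts in degree zero.

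\begin{lemma}\label{lem:laplace}
Let $\cH$ be of Laplace type over $B$, and let $K=\C(B)$.
\begin{enumerate}
\item Subquotients, tensor products and localizations $\cH[1/q]$, $q\in\C[B]$, of modules of Laplace type are of Laplace type. So is the free module of rank one with generator $e^{\zeta g}\prod q_i^{c_i}$, where $g\in\C[B]$, $q_i\in\C[B]^*$, $c_i\in\C$. Each $H^i(\cH)$ is of Laplace type over a point.
\item Multiplication by $\zeta-\zeta_0$ is injective on $\cH$.
\item $\cH_K=K\otimes_{\C[B]}\cH$ is free of finite rank over $K[\zeta^{\pm1}]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A submodule of $\cH$ is the localization of its preimage in $\cR$. The module $\cR_1\otimes_{\C[B][\zeta]}\cR_2$ is the top direct image of $\cR_1\otimes_{\C[B]}\cR_2$ under $t=t_1+t_2$. The localization $\cR[1/q]$ is regular holonomic. The module of rank one comes from the direct image of the regular connection generated by $\prod q_i^{c_i}$ under the embedding $t=g$. Finally, the de Rham complex of $\cR$ along $B$ computes the direct image to $\C_t$, and inverting $\zeta$ is exact.

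(2) Otherwise $\mathcal N=\ker(\partial_t+\zeta_0)\subset\cR$ is nonzero. By Kashiwara's lemma in the variable $\zeta$, it generates a submodule $\mathcal N\boxtimes\C[t]e^{-\zeta_0t}$, and $\mathcal N$ is holonomic on $B$. Choose $b\in B$ at which the derived fibre of $\mathcal N$ is nonzero. The inverse image of this submodule on $\{b\}\times\C$ has a cohomology module which is a nonzero sum of copies of $\C[t]e^{-\zeta_0t}$. It is irregular at infinity, a contradiction.

(3) The module $K\otimes\cR$ is holonomic, hence finitely generated, over $K[t]\langle\partial_t\rangle$. By regularity at $t=\infty$, each generator $v$ is killed by an operator $\sum_{j\leq d}a_j(t)\partial_t^j$ with $a_d\neq0$ and $\deg a_j-j\leq\deg a_d-d$. The highest power $t^m$ in this operator occurs only together with $\partial_t^d$. Thus $\partial_\zeta^mv\in\sum_{j<m}K[\zeta^{\pm1}]\partial_\zeta^jv$, and $\cH_K$ is finitely generated over $K[\zeta^{\pm1}]$. Its torsion submodule is finite-dimensional over $K$ and carries operators with $[\partial_\zeta,\zeta]=1$, so it is zero.
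\end{proof}

\begin{lemma}\label{lem:lift}
Let $\cH$ be of Laplace type, and let $w_0\in\cH/(\zeta-\zeta_0)\cH$ be horizontal along $B$. There is a finite sum $w=\sum_l\phi_l(\zeta)w_l$, with $w_l\in\cH$, which is horizontal in all variables and equals $w_0$ at $\zeta_0$. The functions $\phi_l$ are holomorphic at $\zeta_0$ and solve a linear differential system with coefficients in $\C[\zeta^{\pm1}]$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:laplace}(2) we have an exact sequence
\[
H^0(\cH)\longrightarrow H^0\big(\cH/(\zeta-\zeta_0)\cH\big)\longrightarrow H^1(\cH)\xrightarrow{\ \zeta-\zeta_0\ }H^1(\cH).
\]
The last map is injective by parts (1) and (2), so $w_0$ lifts to $H^0(\cH)$. By part (3), $H^0(\cH)$ has a finite basis $w_l$ over $\C[\zeta^{\pm1}]$. It remains to solve $\partial_\zeta w=0$ in this basis with the given initial value.
\end{proof}

\subsection{The module of integrals}

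We now take $B=S$ and $K=\C(S)$. Let $\cG$ be the space of functions on $S\times\C^*$ of the form
\begin{equation}\label{eq:G}
\zeta^{-2m}\big(\hat\mu(\zeta\omega)+\zeta\hat\mu'(\zeta\omega)\big),\qquad \mu,\mu'\in\cM,\quad m\geq0 .
\end{equation}
It is a $D$-module on $S\times\C^*$.

\begin{lemma}\label{lem:G}
The module $\cG$ is of Laplace type, and $\hat\mu_0\notin(\zeta-\zeta_0)\cG_K$.
\end{lemma}

\begin{proof}
The functions $x_i$, $\nu_i$, $u|_M$ and $\partial_\nu u$ are analytic and algebraic. By the Artin--Mazur theorem~\cite[Theorem 8.4.4]{BCR98}, $M$ embeds in the real locus of a smooth affine variety $Z$ of dimension $n-1$ on which all these functions are regular. (Complex singular points are removed by inverting the sum of the squares of real equations of the singular locus.) The form $d\sigma=\iota_\nu(dx_1\wedge\dots\wedge dx_n)$ is then regular on $Z$ as well.

The top direct image of $\mathcal O_{Z\times S}$ under $(z,\omega)\mapsto(\omega,\omega\cdot x(z))$ is regular holonomic. The associated module of Laplace type is the cokernel of
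\[
d+\zeta\,\omega\cdot dx\wedge{}\ :\ \Omega^{n-2}(Z)\otimes\C[S][\zeta^{\pm1}]\longrightarrow\Omega^{n-1}(Z)\otimes\C[S][\zeta^{\pm1}].
\]
The map $\alpha\mapsto\int_Me^{\zeta\omega\cdot x}\alpha$ is a $D$-linear map from this cokernel to functions, and its image contains $\cG$. So $\cG$ is of Laplace type.

Suppose that $\hat\mu_0=(\zeta-\zeta_0)v$ with $v\in\cG[1/q]$. Lemma~\ref{lem:laplace}(2), applied to $\cG[1/q]/\cG$, gives $v\in\cG$. By~\eqref{eq:mu0}, $v=(\zeta+\zeta_0)\widehat{u\chi_\Omega}$. Write $v$ as in~\eqref{eq:G} and take the odd part under $(\zeta,\omega)\mapsto(-\zeta,-\omega)$. We obtain $\Delta^m(u\chi_\Omega)=\mu'$. In $\Omega$ this reads $\lambda_0^mu=0$, a contradiction.
\end{proof}

In particular $\cE$ is finite-dimensional over $\C(\xi)$, since $K(\zeta)$ is a quadratic extension of $\C(\xi)$.

\subsection{Deformation of the relation}

Put $s=(\xi_1+\ii\xi_2,\xi_3,\dots,\xi_n)$, so that $\C(\xi)=\C(\lambda)(s)$. For a differential field $\LL\supset\C(\lambda)$ of meromorphic germs at $\lambda_0$, we put $\cE_\LL=\LL(s)\otimes_{\C(\xi)}\cE$. This is a connection for the derivations $\partial_\lambda$, $\partial_{s_i}$. Multiplication maps it to the meromorphic germs at a generic point of the sphere $\lambda=\lambda_0$. The kernel $N$ of this map is a subconnection, and $N\cap\cE=0$.

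\begin{proposition}\label{prop:deform}
There is a Picard--Vessiot extension $\LL$ of $\C(\lambda)$, consisting of meromorphic germs at $\lambda_0$, for which $N\neq0$.
\end{proposition}

\begin{proof}
Let $v_1,\dots,v_m$ be a basis of $\cG_K$ over $K[\zeta^{\pm1}]$. Setting $\zeta=\zeta_0$ maps $\cG_K/(\zeta-\zeta_0)\cG_K$ to the meromorphic functions on $S$. The kernel $N_0$ is a connection over $K$. By Lemma~\ref{lem:G}, its rank $r$ is positive.

Let $w_0$ generate $\bigwedge^rN_0$. Then $\nabla w_0=\beta\, w_0$ for a closed rational $1$-form $\beta$. The variety $S$ is rational, and the first de Rham cohomology of a hypersurface complement in affine space is spanned by logarithmic differentials. Hence $\beta=dg+\sum c_i\,dq_i/q_i$ with $g,q_i\in K$ and $c_i\in\C$. Put
\[
\tau=e^{-\zeta g/\zeta_0}\prod q_i^{-c_i}.
\]
Over a sufficiently small affine open set $B\subset S$, the module $\cH=\big(\bigwedge^r\cG\big)\tau$ is of Laplace type, and $w_0\tau$ is a horizontal element of $\cH/(\zeta-\zeta_0)\cH$. Lemma~\ref{lem:lift} extends it to a horizontal section $w\tau$. The coordinates of $w$ in the basis of exterior products of the $v_i$ belong to $\sum_l\phi_lK[\zeta^{\pm1}]$, and they are not all zero.

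Shrink $B$ so that the $v_i$, the connection matrices and these coordinates have no poles over it. The map sending $v_i$ to itself, regarded as a function, is a holomorphic horizontal section of the dual bundle. Its contraction with $w\tau$ is horizontal. The contraction vanishes at $\zeta=\zeta_0$ by the definition of $N_0$, so it vanishes identically. Each of its components is a linear combination of the functions $v_i$ whose coefficients are, up to sign, coordinates of $w$, and every coordinate occurs. Therefore the functions $v_i$ are linearly dependent over the field generated by $K$, $\zeta$ and the $\phi_l$.

As functions of $\lambda$, the germs $\zeta$, $\phi_l$, $\zeta\phi_l$ solve a linear system with coefficients in $\C[\lambda^{\pm1}]$. Let $\LL$ be generated by the entries of a fundamental matrix of this system at $\lambda_0$. Then $\LL(s)\supset K(\zeta)$, and the image of $\cE_\LL$ has dimension less than $m$. On the other hand $\dim\cE\geq m$, because $\cE$ spans $K(\zeta)\otimes\cG$. So $N\neq0$.
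\end{proof}

\section{The antipodal involution}\label{sec:antipodal}

In this section, we use the leading term of the asymptotics to arrange the critical points in pairs.

\begin{proposition}\label{prop:T}
There is $c>0$ such that $T(x)=x-2c\,\nu(x)$ is an involution of $M$ with $\nu\circ T=-\nu$. Moreover, $h_j-h_l$ is not constant if $j\neq l$ and $\epsilon_j=\epsilon_l$.
\end{proposition}

\begin{proof}
Take a nonzero element of $N$, clear denominators and use~\eqref{eq:free}. We obtain a non-trivial relation $\sum_l\phi_l(\lambda)\hat z_l(\xi)=0$ with $\phi_l\in\LL$ and linearly independent $z_l\in\cC$. The determinant $\det\big(\hat z_l(\zeta\omega_i)\big)$ is holomorphic in $\zeta\in\C$ and $\omega_i\in S$, and vanishes on an open set. So it vanishes identically. Hence for every $t>0$ there are functions $a_t$, $b_t$ in a fixed finite-dimensional subspace of $C^\omega(M)$ such that
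\[
\int_M\big(b_t+\ii\, a_t\,\omega\cdot\nu\big)e^{\ii t\omega\cdot x}\,d\sigma=0\quad\text{for all }\omega\in S,\qquad \|a_t\|+\|b_t\|=1 .
\]
Along a sequence $t\to\infty$ they converge to a pair $(a,b)\neq(0,0)$. By~\eqref{eq:sp},
\[
\sum_j(b+\ii\epsilon_ja)(p_j)\,A_j\,e^{\ii th_j}\longrightarrow0\quad\text{uniformly on }U .
\]
Suppose that no difference $h_j-h_l$ with $j\neq l$ is constant. Multiply by $e^{-\ii th_j}$ and integrate against a test function on $U$. The other terms tend to zero, so $b+\ii\epsilon_ja=0$ on $p_j(U)$, and hence on $M$. Since both signs occur, $a=b=0$, a contradiction.

Now take any $j\neq l$ for which $h_j-h_l$ is constant. Taking gradients of the homogeneous extensions gives $p_l=p_j-2c\,\nu(p_j)$ with a constant $c\neq0$. Thus $T(x)=x-2c\,\nu(x)$ maps an open subset of $M$ into $M$, with $\nu\circ T=\epsilon_j\epsilon_l\,\nu$. As $M$ is a closed connected analytic submanifold, both statements hold on all of $M$. If $\epsilon_j=\epsilon_l$, the iterates $x-2kc\,\nu(x)$ all lie in $M$, which is impossible. So $\nu\circ T=-\nu$, and $T$ is an involution. Looking at a maximum point of $\omega\cdot x$ we see that $c>0$.
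\end{proof}

Differentiating $\nu\circ T=-\nu$ and using $dT=1-2c\,d\nu$, we find that no principal curvature $\kappa$ at $x$ equals $1/(2c)$, and that the principal curvatures at $Tx$ are
\begin{equation}\label{eq:kappa}
\kappa'=\frac{\kappa}{2c\kappa-1}.
\end{equation}

\begin{corollary}\label{cor:rational}
We have $\C(M,\nu)=\C(M)$. The leading coefficient of every nonzero element of $\cM$ belongs to $\C(M)$.
\end{corollary}

\begin{proof}
If $\gamma\notin\C(M)$, the field $\C(M,\nu)$ has an automorphism $(x,\nu)\mapsto(x,-\nu)$. Composing it with $T^*$ gives an automorphism $(x,\nu)\mapsto(x-2c\nu,\nu)$. Then $f(x-2kc\,\nu)=0$ on $M$ for all $k\geq0$. So $f$ vanishes on the normal lines and $\gamma=0$, a contradiction.

The generators of $\cM$ therefore have densities in $\C(M)$. Near a point where $\partial_nf\neq0$, use $(x_1,\dots,x_{n-1},f)$ as coordinates. The coordinate vector fields have rational coefficients, and $d\sigma=\pm\gamma\,\delta(f)$. So every element of $\cM$ is locally a finite sum $\sum r_j\,\delta^{(j)}(f)$, where the $r_j\in\C(M)$ are regarded as functions of $x_1,\dots,x_{n-1}$. This gives the second statement.
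\end{proof}

\section{Formal solutions and the block of rank two}\label{sec:formal}

In this section, we use the full expansion at one critical point to shorten the relation of Proposition~\ref{prop:deform} to two terms.

\subsection{The formal solution}

Fix a critical point $p=p_j$ with $\epsilon_j=1$ and put $h=h_j$. Let $\cK$ be the fraction field of $C^\omega(U)$, and let
\[
\cF=e^{\zeta h}\bigoplus_{\alpha\in\C/\Z}\zeta^\alpha\,\cK((\zeta^{-1}))[\log\zeta].
\]
This is a vector space over $\C(\xi)$ on which the derivations $\partial_{\xi_i}$ act. For a layer $\mu$, let $\Phi(\hat\mu)\in\cF$ be the full stationary phase contribution of $p$ to $\hat\mu(\zeta\omega)$. The map $\Phi$ commutes with $\xi_i$ and $\partial_{\xi_i}$, so it extends to $\cE$.

\begin{lemma}\label{lem:injective}
The linear extension of $\Phi$ to $\C((\lambda^{-1}))\otimes_{\C(\lambda)}\cE$ is injective.
\end{lemma}

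\begin{proof}
After clearing denominators and using~\eqref{eq:free}, a nonzero element takes the form $\sum_{k\leq k_0}\lambda^k\hat z_k$. Here the $z_k$ lie in a finite-dimensional subspace of $\cC$ and $z_{k_0}\neq0$. Let $m\in\{0,1\}$ and $g$ be the order and the leading coefficient of $z_{k_0}$. In its image, the coefficient of $e^{\zeta h}\zeta^{2k_0+m-(n-1)/2}$ is $g(p)A_j\neq0$, since the terms with $k<k_0$ have lower degree.
\end{proof}

The next lemma is a form of the classical uniqueness of WKB solutions for systems with simple characteristics.

\begin{lemma}\label{lem:unique}
Let $L\subset\cE$ be a nonzero subconnection. Every $\C(\xi)$-linear map $\Psi:L\to\cF$ commuting with the $\partial_{\xi_i}$ is a constant multiple of $\Phi|_L$.
\end{lemma}

\begin{proof}
The layers $\mu\in\cM$ with $\hat\mu\in L$ form a module over the Weyl algebra, and their transforms span $L$. Multiplying one of them by a power of $f$, we find in this module a nonzero layer $\mu_*$ of order zero.

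For each $\mu\in\cM$ there is a polynomial $r\notin(f)$ with $r\mu\in\C[x]\langle\partial\rangle\mu_*$. For the generators this follows from Corollary~\ref{cor:rational}, and the property is preserved by sums, by multiplication by $x_i$ and by differentiation. Since $e^{-\zeta h}\partial_\xi\, e^{\zeta h}=p(\omega)+\partial_\xi$, the operator $r(\partial_\xi)$ multiplies leading terms by $r(p)\neq0$. So it is injective on $\cF$, and $\Psi$ is determined by $\Psi(\hat\mu_*)$.

Put $V_i=\partial_nf\,\partial_i-\partial_if\,\partial_n$ for $i<n$. Locally $\mu_*=r_0\delta(f)$ with $r_0\in\C(M)$. Write $V_ir_0/r_0=b_i/b$ with polynomials $b_i$ and $b\notin(f)$. The operators
\[
P_0=f,\qquad P_i=bV_i-b_i
\]
annihilate $\mu_*$ locally, hence everywhere. Their principal symbols are, up to sign, $Q_0=f$ and $Q_i=b\,V_i(\xi\cdot x)$, which vanish at $x=p(\omega)$. After taking the transform and conjugating by $e^{\zeta h}$, the homogeneous part of highest degree of $P_i$ is therefore a first order operator
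\begin{equation}\label{eq:transport}
\pm\sum_k\frac{\partial Q_i}{\partial x_k}(p,\xi)\,\partial_{\xi_k}+c_i(\xi),\qquad i=0,\dots,n-1 .
\end{equation}
The matrix $(\partial Q_i/\partial x_k)$ is invertible for generic $\omega$, because the critical point is non-degenerate.

The leading term of each nonzero component of $\Psi(\hat\mu_*)$ in the direct sum $\cF$ is killed by the operators~\eqref{eq:transport}. So is the leading term of $\Phi(\hat\mu_*)$. Their ratio is killed by every $\partial_{\xi_k}$, so it is a constant $C$. In particular there is at most one nonzero component, and the two leading terms have the same degree. The same argument applied to $\Psi-C\Phi$ shows that $(\Psi-C\Phi)(\hat\mu_*)=0$.
\end{proof}

\subsection{A relation with two terms}

We use the Galois theory of linear differential equations and their formal classification, as presented in~\cite[Chapters 1 and 3]{PS03}.

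\begin{proposition}\label{prop:pair}
There are nonzero $\mu_1,\mu_2\in\cM$ such that $\hat\mu_2/\hat\mu_1$ is a function of $\lambda$ alone, and this function is not rational.
\end{proposition}

\begin{proof}
Let $\LL$ and $N$ be as in Proposition~\ref{prop:deform}, and let $\Gamma$ be the differential Galois group of $\LL$. Its fixed fields in $\LL$ and $\LL(s)$ are $\C(\lambda)$ and $\C(\xi)$. A $\Gamma$-stable subspace of a vector space obtained by extension of scalars is defined over the fixed field, as one sees from its reduced row echelon basis.

\emph{The algebra of endomorphisms.} The sum of all simple subconnections of $\cE_\LL$ is $\Gamma$-stable. So it equals $L_\LL$ for a subconnection $L\subset\cE$. The algebra $\cB$ of horizontal endomorphisms of $L_\LL$ is a finite-dimensional semisimple $\C$-algebra. The subconnection $N\cap L_\LL$ is nonzero, and it is proper because $N\cap L=0$. Hence it is the image of an idempotent $e\in\cB$ different from $0$ and $1$.

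In a basis of $L$, an element of $\cB$ has poles only along irreducible polynomials of $\LL[s]$ that divide a denominator of the connection matrices. Indeed, along any other polynomial some $\partial_{s_i}$ would raise the order of the pole. Therefore $\LL\otimes_\C\cB$ is a $\Gamma$-stable subspace of $\LL\otimes_{\C(\lambda)}\End_{\C(\xi)}L$, and
\[
\LL\otimes_\C\cB=\LL\otimes_{\C(\lambda)}\cA
\]
for a $\C(\lambda)$-algebra $\cA\subset\End_{\C(\xi)}L$. This algebra is killed by the $\partial_{s_i}$ and is stable under $\partial_\lambda$.

\emph{The bound on its rank.} Let $\cU=\bigoplus_q\cU_0\,e^q$ be the universal Picard--Vessiot ring of $\C((\lambda^{-1}))$. Here $q$ runs over the polynomials without constant term in positive rational powers of $\lambda$, and
\[
\cU_0=\bigoplus_{\alpha\in\C/\Z}\lambda^\alpha\,\C((\lambda^{-1}))[\log\lambda].
\]
The horizontal elements of $\cU\otimes\cA$ form a $\C$-algebra $\cB'$ with $\cU\otimes\cB'=\cU\otimes\cA$. It is thus semisimple and isomorphic to $\cB$. The grading by $q$ defines an action of a torus on $\cB'$, necessarily by inner automorphisms. Hence the part $\cB_0'$ of degree zero contains a maximal commutative semisimple subalgebra. Writing $\cB\cong\prod_iM_{d_i}(\C)$, we get $\sum d_i\leq\dim\cB'_0$.

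The space $\cB_0'$ is the direct sum of its parts $\cB'_{0,\alpha}$, $\alpha\in\C/\Z$. For $\theta\in\cB'_{0,\alpha}$, the map $\Phi\circ\theta:L\to\cF$ commutes with all derivations. By Lemma~\ref{lem:unique} it equals $C(\theta)\Phi$ with $C(\theta)\in\C$. If $\theta\neq0$, Lemma~\ref{lem:injective}, applied to the coefficient of each power of $\log\lambda$, shows that $C(\theta)\neq0$. Thus $\dim\cB'_{0,\alpha}\leq1$, and comparing powers of $\zeta$ shows that $\cB'_{0,\alpha}=0$ unless $2\alpha\in\Z$. So $\dim\cB'_0\leq2$. Since $\cB$ contains $e$, it is $\C^2$ or $M_2(\C)$.

\emph{The relation.} If $\cB=\C^2$, then $\cA$ has a basis $1,\theta$, and $e$ is a nonzero multiple of $\theta-\psi$ with $\psi\in\LL$. Since $eL_\LL\subset N$, we have $\theta v=\psi v$ as functions, for all $v\in L$. As $\theta$ is not a scalar, $\psi$ is not rational.

If $\cB=M_2(\C)$, then $\cA\cong M_2(\C(\lambda))$ by Tsen's theorem. Let $e_{ij}$ be the matrix units. The right ideal generated by $e$ in $M_2(\LL)$ contains a nonzero element $\psi_1e_{11}+\psi_2e_{21}$. Choose $v\in L$ with $v_1=e_{11}v\neq0$, and put $v_2=e_{21}v$. Then $v_1,v_2$ are independent over $\C(\xi)$, and $\psi_1v_1+\psi_2v_2=0$ as functions.

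In both cases two elements of $\cE$ have a ratio in $\LL\setminus\C(\lambda)$. Clearing denominators gives $\mu_1$ and $\mu_2$.
\end{proof}

\begin{remark}
For the unit disc one can take $\hat\mu_1=I_0(\zeta)$ and $\hat\mu_2=\zeta I_1(\zeta)$. The two classes $\alpha=0,\frac12$ in the proof reflect the two formal solutions exchanged by $\zeta\mapsto-\zeta$. They play the role of the pair of formal solutions indexed by $\pm p$ in~\cite{CH22}.
\end{remark}

\section{The radial factor}\label{sec:radial}

In this section, we show that some layer is a convolution with a radial distribution supported in the ball of radius $c$.

\subsection{Spheres of zeros}

\begin{proposition}\label{prop:zeros}
There is a nonzero $\mu\in\cM$ whose transform vanishes on the spheres $\lambda=\zeta_k^2$, $k\geq k_0$, where
\begin{equation}\label{eq:zeros}
\zeta_k=\frac{\pi\ii}{c}(k+\beta)+O(k^{-1})
\end{equation}
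for some $\beta\in\C$. Its leading coefficient $g$ satisfies, for a constant $C'$,
\begin{equation}\label{eq:square}
\det(1-2c\,d\nu)=C'\Big(\frac{g}{g\circ T}\Big)^2 .
\end{equation}
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:pair} and analytic continuation,
\begin{equation}\label{eq:cross}
\hat\mu_1(\zeta\omega)\,\hat\mu_2(\zeta\omega')=\hat\mu_2(\zeta\omega)\,\hat\mu_1(\zeta\omega')
\end{equation}
for all $\zeta\in\C$ and $\omega,\omega'\in S$. Take $\omega,\omega'$ real and close to the normal at a point of $M$ farthest from the origin. The corresponding height functions have unique non-degenerate maxima. Laplace's method for real $\zeta\to+\infty$ shows that the leading coefficients of $\mu_1$ and $\mu_2$ are proportional on an open set, hence on $M$.

If the orders $m_1\leq m_2$ have the same parity, we can lower the order of $\mu_2$ by subtracting a multiple of $\Delta^{(m_2-m_1)/2}\mu_1$. The ratio remains a non-rational function of $\lambda$, so the new layer is nonzero and the previous paragraph applies again. After finitely many steps, renumbering and rescaling, $m_1$ is even, $m_2$ is odd, and both layers have the same leading coefficient $g$. Shrink $U$ so that no $g(p_j)$ vanishes.

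Put $F_i=\zeta^{(n-1)/2-m_i}\hat\mu_i(\zeta\omega)$ and $G_\pm=(F_1\pm F_2)/2$. The involution $T$ pairs the critical points of opposite signs and shifts the critical values by $2c$. So~\eqref{eq:sp} gives $G_\pm=E_\pm+O(|\zeta|^{-1})$, with
\[
E_+=\sum_{\epsilon_j=1}a_j\,e^{\zeta h_j},\qquad E_-=e^{-2c\zeta}\sum_{\epsilon_j=1}a_j'\,e^{\zeta h_j}.
\]
Here $a_j=g(p_j)A_j$, and $a_j'$ is the corresponding amplitude at $Tp_j$.

The identity~\eqref{eq:cross} holds for the pair $G_+,G_-$. It holds for $E_+,E_-$ as well, because an exponential sum with real exponents that tends to zero along the imaginary axis vanishes. Thus
\[
\sum_{j,l}\big(a_j(\omega)a_l'(\omega')-a_j'(\omega)a_l(\omega')\big)\,e^{\zeta(h_j(\omega)+h_l(\omega'))}=0 .
\]
By Proposition~\ref{prop:T}, these exponents are distinct for generic $(\omega,\omega')$. Hence all the ratios $a_j/a_j'$ are equal to one constant $C\neq0$, and $E_+=Ce^{2c\zeta}E_-$. Squaring $a_j=Ca_j'$ and using~\eqref{eq:kappa} gives~\eqref{eq:square} on an open set, hence on $M$.

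Fix a vertical strip containing in its interior the zeros of $1+Ce^{2c\zeta}$. When we average $|E_-|^2$ against a non-negative test function on $U$, the mixed terms tend to zero as $\Im\zeta\to+\infty$. So there is $\delta>0$ such that, for every $\zeta$ high enough in the strip, $|G_-(\zeta,\omega)|\geq\delta$ for some $\omega\in U$. Consequently $G_+=R(\zeta)G_-$, where $R$ is holomorphic in that part of the strip and
\[
R(\zeta)=Ce^{2c\zeta}+O(|\zeta|^{-1}).
\]
By Rouch\'e's theorem, $1+R$ has zeros of the form~\eqref{eq:zeros}. Since $F_1=(1+R)G_-$, the function $\hat\mu_1(\zeta_k\omega)$ vanishes on $U$, hence on $S$. We take $\mu=\mu_1$.
\end{proof}

\subsection{Interior balls}

\begin{proposition}\label{prop:balls}
For every $x\in M$, the open ball of radius $c$ centred at $x-c\,\nu(x)$ is contained in $\Omega$.
\end{proposition}

\begin{proof}
Take $k_0$ large and put $\phi(\lambda)=\prod_{k\geq k_0}(1-\lambda/\zeta_k^2)$. With $\zeta=\pi\ii w/c$, compare $\phi(\zeta^2)$ with
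\[
\prod_{k\geq k_0}\Big(1-\frac{w^2}{(k+\beta)^2}\Big)=\frac{\Gamma(k_0+\beta)^2}{\Gamma(k_0+\beta-w)\,\Gamma(k_0+\beta+w)} .
\]
Outside the discs $|w\mp(k+\beta)|<1/4$, the sums $\sum_kk^{-1}|k+\beta\mp w|^{-1}$ are uniformly bounded by the Cauchy--Schwarz inequality. By~\eqref{eq:zeros}, the ratio of the two products is bounded there from above and from below. The reflection formula and Stirling's formula then give constants $C,m$ such that
\begin{equation}\label{eq:bounds}
C^{-1}(1+|\zeta|)^{-m}e^{c|\Re\zeta|}\leq|\phi(\zeta^2)|\leq C(1+|\zeta|)^{m}e^{c|\Re\zeta|}
\end{equation}
outside the discs. The upper bound holds everywhere by the maximum principle.

By the Paley--Wiener--Schwartz theorem, $\phi(\zeta^2)$ is the transform of an even distribution $\varphi$ on $\R$ whose support has convex hull $[-c,c]$. Since $|\Re\zeta|\leq|\Re\xi|$ when $\zeta^2=\xi\cdot\xi$, we also have $\phi(\xi\cdot\xi)=\hat\rho(\xi)$ with $\supp\rho\subset\overline B(0,c)$.

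Let $\mu$ be as in Proposition~\ref{prop:zeros}. The zeros of $\phi$ are simple, so $\hat\mu/\hat\rho$ is entire. By~\eqref{eq:bounds}, every point of $\ii\R^n$ lies within a bounded distance of a point where $|\hat\rho|$ is at least a fixed inverse power of $2+|\xi|$. Thus $\hat\rho$ is slowly decreasing. Ehrenpreis' division theorem~\cite[Theorem 16.3.10]{Hor83} says that in this case an entire quotient is the transform of a compactly supported distribution. So $\mu=\rho*a$ with $a$ compactly supported.

We have $\supp\mu=M$. By Lemma~\ref{lem:support}, $B(y,c)\subset\Omega$ for all $y\in\supp a$. On the other hand $M\subset\supp a+\overline B(0,c)$. So every $x\in M$ lies on the boundary of one of these balls. That ball is tangent to $M$ at $x$, and its centre is $x-c\,\nu(x)$.
\end{proof}

\section{Rigidity}\label{sec:rigidity}

In this section, we determine the shape of the domain and return to the Pompeiu problem.

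\subsection{Domains with rational Cauchy data}

We call $\Omega$ a \emph{tube} around a submanifold $Y$ if, for some $c>0$, the map $(y,v)\mapsto y+v$ is a homeomorphism from the bundle of normal vectors of length less than $c$ onto $\Omega$. A tube around a point is a ball.

\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^n$, $n\geq2$, be an algebraic domain that carries a solution with rational Cauchy data. Then $\Omega$ is a tube around a closed connected analytic submanifold $Y$ with $\dim Y\neq1,n-1$. If $\partial\Omega$ is homeomorphic to a sphere, or if $n\leq3$, then $\Omega$ is a ball.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:balls}, all principal curvatures are at most $1/c$. If $\kappa>1/(2c)$, the inequality $\kappa'\leq1/c$ in~\eqref{eq:kappa} gives $\kappa\geq1/c$. So each principal curvature is either equal to $1/c$ or smaller than $1/(2c)$. The multiplicity of $1/c$ is therefore constant, and the map $\pi(x)=x-c\,\nu(x)$ has constant rank $d$. Put $Y=\pi(M)$.

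Near a given point $x$, the image of $\pi$ is a connected analytic submanifold $Y_1$ of dimension $d$. Since $\nu\cdot d\pi=0$, the map $(\pi,\nu)$ identifies a neighbourhood of $x$ with an open subset of the unit normal bundle of $Y_1$. By analytic continuation, and by using $T$ if $d=n-1$, we get $y+c\eta\in M$ for all $y\in Y_1$ and all unit normals $\eta$ at $y$. Every point of $Y$ has distance $c$ from $M$, so $Y$ contains no point $y+t\eta$ with $0<t<c$. Thus $Y$ coincides with $Y_1$ near $\pi(x)$. It follows that $Y$ is a closed connected submanifold, and that $(y,\eta)\mapsto y+c\eta$ is a diffeomorphism from its unit normal bundle onto $M$.

Let $z\in\Omega$ and let $x$ be a nearest point of $M$. Then $z=x-t\nu(x)$, and $0<t\leq c$ because $Tx\in M$. Conversely, by Proposition~\ref{prop:balls} every such point lies in $\Omega$ at distance $t$ from $M$, and for $t<c$ its only nearest point is $x$. So the open normal disc bundle maps bijectively onto $\Omega$, and $\Omega$ is a tube by invariance of domain.

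A closed hypersurface in $\R^n$ is two-sided and $M$ is connected, so $d\neq n-1$. Suppose that $d=1$ and $n\geq3$, and let $\mathbf k\not\equiv0$ be the curvature vector of the closed curve $Y$. Then
\[
\det(1-2c\,d\nu)=\pm\frac{1+c\,\mathbf k\cdot\nu}{1-c\,\mathbf k\cdot\nu}.
\]
On a generic great circle of a generic normal sphere this equals $\pm(1+b\cos\theta)/(1-b\cos\theta)$ with $0<b<1$. As a rational function of $e^{\ii\theta}$ it has simple zeros. By~\eqref{eq:square} and Corollary~\ref{cor:rational} it is the square of a rational function, a contradiction. In particular $d=0$ when $n\leq3$.

Finally, if $M$ is homeomorphic to a sphere, then $\Omega$ has the homology of a point by Alexander duality. Since $\Omega$ retracts by deformation onto $Y$ and $H_d(Y;\Z/2)\neq0$, we get $d=0$.
\end{proof}

The theorem applies whenever $u$ and $\partial_\nu u$ are constant on the boundary. It thus proves the conjectures of Schiffer and Berenstein for algebraic domains bounded by a topological sphere.

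\begin{remark}
The assumption $\lambda_0\neq0$ is needed, as harmonic polynomials show. Tubes cannot be removed from the theorem either. In $\R^4$ put $r=(x_1^2+x_2^2+x_3^2)^{1/2}$ and $\varrho=((r-R)^2+x_4^2)^{1/2}$, and let $\Omega=\{\varrho<c\}$ with $c<R$. The function $u=I_0(\zeta_0\varrho)/r$ solves $\Delta u=\lambda_0u$ in $\Omega$. Its Cauchy data are rational in $r$, and $2Rr=|x|^2+R^2-c^2$ on the boundary.
\end{remark}

\subsection{The Pompeiu property}

\begin{theorem}\label{thm:pompeiu}
Let $\Omega\subset\R^n$, $n\geq2$, be a bounded Lipschitz domain whose boundary is connected and contained in the zero set of a nonzero polynomial. Assume that $\partial\Omega$ is homeomorphic to a sphere, or that $n\leq3$. Then $\Omega$ has the Pompeiu property if and only if it is not a ball.
\end{theorem}

\begin{proof}
We use the following result of Williams~\cite{Wil76,Wil81}. If a bounded Lipschitz domain with connected boundary fails to have the Pompeiu property, then its boundary is real-analytic, and~\eqref{eq:schiffer} has a solution $u\in C^1(\overline\Omega)$ for some $\lambda_0\neq0$. In that case $\Omega$ is an algebraic domain and $u$ has rational Cauchy data. By Theorem~\ref{thm:main}, $\Omega$ is a ball.

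Conversely, the transform of the characteristic function of a ball is radial and has a zero $\xi$. The integral of $e^{\xi\cdot x}$ then vanishes over every congruent ball.
\end{proof}

\appendix

\section{A support lemma}\label{sec:support}

The following lemma is a version of John's uniqueness theorem for spherical means~\cite{Joh55}. See~\cite{Vol03} for general radial convolution equations. We include a proof of the form that we need.

\begin{lemma}\label{lem:support}
Let $\varphi$ be an even distribution on $\R$ whose support has convex hull $[-c,c]$, and define $\rho$ by $\hat\rho(\zeta\omega)=\hat\varphi(\zeta)$. Let $a\neq0$ be a compactly supported distribution on $\R^n$, and let $G$ be the unbounded component of the complement of $\supp(\rho*a)$. Then $\dist(x,\supp a)\geq c$ for all $x\in G$.
\end{lemma}

\begin{proof}
A given point of $G$ stays in the unbounded component when $a$ is convolved with a mollifier of small support. So we may assume that $a$ is smooth. Put
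\[
d(x)=\dist(x,\supp(\rho*a)),\qquad d'(x)=\dist(x,\supp a).
\]
Let $w(x,t)$ solve the wave equation with initial data $(a,0)$, so that $\hat w=\cosh(t\zeta)\,\hat a$. The convolution $W=\varphi*w$ in the variable $t$ solves the wave equation with initial data $(\rho*a,0)$. By finite speed of propagation, $w(x,t)=0$ for $|t|<d'(x)$, and $W(x,t)=0$ for $|t|<d(x)$.

Suppose that $d'(x)>c$, and let $w_\pm$ be the parts of $w(x,\cdot)$ supported in $\pm t>0$. Then $\varphi*w_\pm$ is supported in $\pm t>0$, so $\varphi*w_+$ vanishes for $t<d(x)$. By Titchmarsh's convolution theorem, $w_+$ vanishes for $t<d(x)+c$. Since $w$ is even in $t$, it vanishes for $|t|<d(x)+c$.

This holds on the open set $\{d'>c\}$. By Holmgren's theorem, a solution of the wave equation that vanishes on $B(x,\varepsilon)\times(-R,R)$ vanishes on $B(x,R)\times\{0\}$. Hence $d'(x)>c$ implies $d'(x)\geq d(x)+c$. As $d>0$ on $G$, the set $G\cap\{d'>c\}$ is both open and closed in $G$. It contains all distant points, so it is equal to $G$.
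\end{proof}

\begin{thebibliography}{ABKVY22}

\bibitem[ABKVY22]{ABKVY22} M.~Agranovsky, J.~Boman, A.~Koldobsky, V.~Vassiliev and V.~Yaskin, \emph{Algebraically integrable bodies and related properties of the Radon transform}, arXiv:2212.07510.

\bibitem[BCR98]{BCR98} J.~Bochnak, M.~Coste and M.-F.~Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem[Ber80]{Ber80} C.~A.~Berenstein, \emph{An inverse spectral theorem and its relation to the Pompeiu problem}, J. Analyse Math. \textbf{37} (1980).

\bibitem[BK97]{BK97} C.~A.~Berenstein and D.~Khavinson, \emph{Do solid tori have the Pompeiu property?}, Exposition. Math. \textbf{15} (1997).

\bibitem[BST73]{BST73} L.~Brown, B.~M.~Schreiber and B.~A.~Taylor, \emph{Spectral synthesis and the Pompeiu problem}, Ann. Inst. Fourier \textbf{23} (1973).

\bibitem[BY87]{BY87} C.~A.~Berenstein and P.~C.~Yang, \emph{An inverse Neumann problem}, J. Reine Angew. Math. \textbf{382} (1987).

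\bibitem[CD26]{CD26} G.~Cao-Labora and J.~de Dios Pont, \emph{Counterexamples to Schiffer's conjecture}, preprint, 2026.

\bibitem[CH22]{CH22} G.~Carlet and F.~Hern\'andez Iglesias, \emph{Infinite-dimensional Dubrovin--Frobenius manifolds and the Stokes phenomenon}, arXiv preprint, March 2022.

\bibitem[CS26]{CS26} M.~Colbrook and G.~Stepaniants, \emph{A computer-assisted counterexample to the planar Pompeiu and Schiffer conjectures}, preprint, 2026.

\bibitem[Ebe93]{Ebe93} P.~Ebenfelt, \emph{Singularities of the solution to a certain Cauchy problem and an application to the Pompeiu problem}, Duke Math. J. \textbf{71} (1993).

\bibitem[Ebe94]{Ebe94} P.~Ebenfelt, \emph{Propagation of singularities from singular and infinite points in certain complex-analytic Cauchy problems and an application to the Pompeiu problem}, Duke Math. J. \textbf{73} (1994).

\bibitem[GS94]{GS94} N.~Garofalo and F.~Segala, \emph{Univalent functions and the Pompeiu problem}, Trans. Amer. Math. Soc. \textbf{346} (1994).

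\bibitem[H\"or83]{Hor83} L.~H\"ormander, \emph{The analysis of linear partial differential operators I, II}, Springer, 1983.

\bibitem[HTT08]{HTT08} R.~Hotta, K.~Takeuchi and T.~Tanisaki, \emph{$D$-modules, perverse sheaves, and representation theory}, Birkh\"auser, 2008.

\bibitem[Joh55]{Joh55} F.~John, \emph{Plane waves and spherical means applied to partial differential equations}, Interscience, 1955.

\bibitem[Joh94]{Joh94} G.~Johnsson, \emph{The Cauchy problem in $\C^N$ for linear second order partial differential equations with data on a quadric surface}, Trans. Amer. Math. Soc. \textbf{344} (1994).

\bibitem[Pom29]{Pom29} D.~Pompeiu, \emph{Sur certains syst\`emes d'\'equations lin\'eaires et sur une propri\'et\'e int\'egrale des fonctions de plusieurs variables}, C. R. Acad. Sci. Paris \textbf{188} (1929).

\bibitem[PS03]{PS03} M.~van der Put and M.~F.~Singer, \emph{Galois theory of linear differential equations}, Springer, 2003.

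\bibitem[Sha26]{Sha26} J.~Shan, \emph{Algebraically integrable smooth convex bodies}, arXiv:2610.19660.

\bibitem[Vol03]{Vol03} V.~V.~Volchkov, \emph{Integral geometry and convolution equations}, Kluwer, 2003.

\bibitem[Wil76]{Wil76} S.~A.~Williams, \emph{A partial solution of the Pompeiu problem}, Math. Ann. \textbf{223} (1976).

\bibitem[Wil81]{Wil81} S.~A.~Williams, \emph{Analyticity of the boundary for Lipschitz domains without the Pompeiu property}, Indiana Univ. Math. J. \textbf{30} (1981).

\bibitem[Yau82]{Yau82} S.-T.~Yau, \emph{Problem section}, Seminar on Differential Geometry, Ann. of Math. Stud. 102, Princeton University Press, 1982.

\end{thebibliography}

\end{document}
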